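# The vortex filament conjecture for Hölder continuous, locally energy-conserving Euler flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a smooth embedded closed curve evolve by the binormal flow. We construct Hölder continuous weak solutions of the three-dimensional Euler equations whose vorticity is supported in a tube of radius $O(\varepsilon)$ that follows this evolution as $\varepsilon\to0$. The solutions satisfy the local energy equality. No symmetry is assumed, and the result holds on any compact time interval on which the curve stays embedded. The centre of the tube solves the Rosenhead filament equation. We prove that this equation converges to the binormal flow, and that it is the only possible law of motion for such tubes, up to a velocity error $o(1)$.

## 1. Introduction

Consider the Euler equations in $\mathbb R^3$,
$$\partial_tu+\operatorname{div}(u\otimes u)+\nabla p=0,\qquad \operatorname{div}u=0.\tag{1}$$
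Put $\ell=\log(1/\varepsilon)$. Da Rios found formally in 1906 that a vortex tube of radius $\varepsilon$ and circulation $4\pi$ moves, in the time variable $\tau=\ell t$, by the binormal flow
$$\partial_\tau\gamma=\gamma_s\times\gamma_{ss}.\tag{2}$$
The *vortex filament conjecture* [JS, DPMW] asserts that each solution of (2) is realized in this way by solutions of (1).

### Previous results

The conjecture is known for lines, circles [F, BCM, GJZ] and helices [DPMW], where symmetry reduces it to a two-dimensional problem. The recent survey [DMV] lists the general case as open.

For general curves the best result is conditional. Jerrard and Seis [JS] consider energy-conserving weak solutions. They prove that *if* the vorticity stays $\varepsilon$-concentrated around some curve, then that curve follows (2) up to an error $O(\ell^{-1/2})$. They raise the possibility of constructing such solutions by convex integration, and note that the regime may be too rigid for that method. Gancedo, Hidalgo-Torné and Mengual [GHM] used convex integration to construct dissipative flows with a thickening core, starting from a circular filament. Related problems for the Navier–Stokes and Gross–Pitaevskii equations are treated in [FV, FIV] and [PJMW].

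In practice, filaments are computed with a regularized Biot–Savart law [R, M]. Local existence for this model is due to Berselli and Bessaih [BB], and global existence to Berselli and Gubinelli [BG]. Their bounds degenerate as the regularization is removed. To my knowledge, the connection of these models with the dynamics of (1) and (2) for general curves has remained formal [MS].

### Setting

Closed curves are parametrized at constant speed by $\sigma\in\mathbb T=\mathbb R/\mathbb Z$. We write $L$ for the length, $s=L\sigma$ for arclength, $T=\gamma_s$ and $B=T\times T_s$. A family of curves is **bounded** if $L\in[\frac12,2]$, the family is bounded in every $C^m$, and $|\gamma(\sigma)-\gamma(\sigma')|\ge c\operatorname{dist}(\sigma,\sigma')$ for a fixed $c>0$.

A **kernel** is a function $k\in C^\infty[0,\infty)$ with
$$|\partial_q^j(k(q)-q^{-3/2})|\le C_jq^{-5/2-j}\qquad(q\ge1,\ j\ge0).$$
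Rosenhead's kernel is $k^R(q)=(1+q)^{-3/2}$. Put $k_\delta(q)=\delta^{-3}k(q/\delta^2)$ and
$$V^k_\delta[\gamma](s)=\int_{-L/2}^{L/2}k_\delta(|\Delta|^2)\,\Delta\times T(s+h)\,dh,\qquad \Delta=\gamma(s+h)-\gamma(s).$$
The filament model is
$$\partial_t\gamma=V^k_\delta[\gamma]+wT,\qquad \delta=\varepsilon L^{-\vartheta},\quad\vartheta\in\{0,\tfrac12\}.\tag{3}$$
The mean-zero function $w$ only keeps the parametrization at constant speed. The case $\vartheta=0$ is the fixed regularization of [BB, BG]. For $\vartheta=\frac12$ the core keeps its volume.

Define the core constant
$$c(k)=\lim_{X\to\infty}\Big(\int_0^Xk(h^2)h^2\,dh-\log X\Big),\qquad\text{so that}\quad c(k_a)=c(k)-\log a .$$

Fix a smooth radial $\rho\ge0$ of mass one, supported in the open unit ball, and let $\rho_\delta=\delta^{-3}\rho(\cdot/\delta)$. The **model vortex** $U[\gamma]$ is the decaying divergence-free field with
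$$\operatorname{curl}U[\gamma]=4\pi\oint\rho_\delta(x-\gamma)\,T\,ds,\qquad\delta=\varepsilon L^{-1/2}.$$
It has size $\varepsilon^{-1}$ in the core. By Newton's theorem, the formula $\nabla\varphi(x)=-k(|x|^2)x$ defines kernels $k^\rho$ and $k^{\rho\rho}$ for $\varphi=\rho*|x|^{-1}$ and $\varphi=\rho*\rho*|x|^{-1}$. We call $k$ **matched** if
$$c(k)=c(k^{\rho\rho})+\tfrac12.\tag{4}$$
Every kernel, including Rosenhead's, has exactly one matched dilate.

### Results

Throughout, $\gamma^0:[0,\tau_*]\times\mathbb T\to\mathbb R^3$ is a smooth unit-speed solution of (2) that is embedded at each time. We put $I=[0,\tau_*/\ell]$ and take $\varepsilon$ small. Constants may depend on $\gamma^0,\rho,k$, but not on $\varepsilon$.

**Theorem A (existence).** *There are a weak solution $(u,p)\in C^{1/100}(I\times\mathbb R^3)$ of (1) and a bounded family of curves $\gamma^\varepsilon(t)$, with $\gamma^\varepsilon(0)=\gamma^0(0)$, such that:*

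1. *The local energy equality $\partial_t\frac{|u|^2}2+\operatorname{div}\big((\frac{|u|^2}2+p)u\big)=0$ holds. The kinetic energy is constant and equals $4\pi\ell+O(1)$.*
2. *$\|\gamma^\varepsilon(\tau/\ell)-\gamma^0(\tau)\|_{H^2}\le C/\ell$ for $0\le\tau\le\tau_*$.*
3. *There are compact sets $D_t$, within distance $C\varepsilon$ of $\gamma^\varepsilon(t)$, outside which $u(t)$ is exactly the irrotational Biot–Savart field of the line vortex $\gamma^\varepsilon(t)$ with circulation $4\pi$. Particles outside $D_t$ stay outside.*
4. *$\|u-U[\gamma^\varepsilon]\|_{L^\infty}\le C\varepsilon^{-1}(\varepsilon\ell)^{1/3}$.*

*In particular, for all $\psi\in C_c^\infty(\mathbb R^3;\mathbb R^3)$ and $0\le \tau\le\tau_*$,*
$$\Big|\langle\operatorname{curl}u(\tau/\ell),\psi\rangle-4\pi\oint_{\gamma^0(\tau)}\psi\cdot T\,ds\Big|\le\frac C\ell\|\operatorname{curl}\psi\|_{L^\infty}.\tag{5}$$
*One may take for $\gamma^\varepsilon$ the solution of (3) with $\vartheta=\frac12$ and any matched kernel.*

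**Theorem B (localized induction).** *For every kernel and $\vartheta\in\{0,\frac12\}$, the solution $\gamma^\varepsilon$ of (3) with initial curve $\gamma^0(0)$ exists on $I$. The curves $\gamma^\varepsilon(t)$ form a bounded family and satisfy the estimate in A(2).*

**Theorem C (the law of motion is forced).** *Let $\Lambda^\varepsilon(t)$, $t\in I$, be a bounded family such that $\Lambda^\varepsilon(\tau/\ell,\sigma)$ is bounded in every $C^m_{\tau,\sigma}$. Suppose that some weak solution of (1) satisfies $\sup_I\|u-U[\Lambda^\varepsilon]\|_{L^2}\le\eta\le1$. Let $k$ be matched and $\delta=\varepsilon L^{-1/2}$. Then, for $0\le\chi\in C^\infty_c(0,\tau_*)$,*
$$\int\chi(\tau)\oint\big|T\times(\partial_t\Lambda^\varepsilon-V^k_\delta[\Lambda^\varepsilon])\big|^2\,ds\,d\tau\le C\ell^2(\eta+\varepsilon),$$
*where $C$ also depends on $\chi$ and on the bounds for $\Lambda^\varepsilon$.*

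The solutions of Theorem A have $\eta\lesssim(\varepsilon\ell)^{1/3}$. At that accuracy Theorem C determines the normal velocity up to $o(1)$, including the nonlocal term and the core constant.

**Scope.** Theorem A proves the conjecture in the class of conservative weak solutions used in [JS]. The centre curve has length $1+O(1/\ell)$, whereas the conditional theorem of [JS] assumes exactly constant length. We do not use that theorem. The conjecture for *smooth* solutions is not proved here. Inside the core our vorticity is only a distribution, and the initial velocity is part of the construction.

## 2. Expansions

For a unit vector $T$, let $y^\perp=y-(y\cdot T)T$. The straight model vortex is
$$U_0(y)=\Omega(|y^\perp|)\,T\times y,\qquad\Omega(r)=\int_{\mathbb R}k^\rho_\delta(r^2+h^2)\,dh.$$
We have $\Omega(r)=2/r^2$ for $r\ge\delta$. With $\Gamma=r^2\Omega$, its vorticity is $\Gamma'/r=4\pi\int\rho_\delta(y+hT)\,dh$. Hence
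$$\int\rho_\delta\,\Omega\,|y^\perp|^2dy=\tfrac12\int_0^\infty\Gamma\Gamma'\,dr=1.\tag{6}$$

**Lemma 1.** *On a bounded family, with $\varepsilon/2\le\delta\le2\varepsilon$:*

(a) *$V^k_\delta=\ell B+O(1)$ in every $C^m$.*

(b) *$V^k_\delta-V^{\tilde k}_\delta=(c(k)-c(\tilde k))B+O(\varepsilon^2\ell)$, uniformly over kernels with common bounds.*

(c) *Write $U[\gamma](\gamma(s)+y)=U_0(y)+Z(s,y)$, with $T=T(s)$ in $U_0$. For $K\ge2$, $|y|\le K\varepsilon$ and $\varepsilon\le\varepsilon_0(K)$, we have $|Z|\le C\ell$ and $|\nabla_yZ|\le C_K/\varepsilon$. The constant $C$ is independent of $K$.*

*Proof.* Taylor's formula gives, with all $s$-derivatives,
$$|\Delta|^2=h^2+O(h^4),\qquad\Delta\times T(s+h)=\tfrac12h^2B+h^3B_1(s)+O(h^4).$$
Also $|\Delta|\gtrsim|h|$ and $|k_\delta^{(j)}(q)|\lesssim(q+\varepsilon^2)^{-3/2-j}$. The integrand of $V^k_\delta$ is therefore
$$k_\delta(h^2)\big(\tfrac12h^2B+h^3B_1\big)+O\big(h^4(|h|+\varepsilon)^{-3}\big).$$
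The odd term integrates to zero, and
$$\int_0^{L/2}k_\delta(h^2)h^2dh=\log\frac L{2\delta}+c(k)+O(\varepsilon^2).$$
This proves (a). For $k-\tilde k$ the kernel bounds gain a factor $\varepsilon^2/(q+\varepsilon^2)$. The remainder then integrates to $O(\varepsilon^2\ell)$, which proves (b).

For (c), put $\mathcal K(x)=k^\rho_\delta(|x|^2)x$, so that $|\nabla^j\mathcal K|\lesssim(|x|+\varepsilon)^{-2-j}$. Then
$$Z=\int_{-L/2}^{L/2}\mathcal K(\Delta-y)\times T(s+h)\,dh-\int_{\mathbb R}\mathcal K(hT-y)\times T\,dh.$$
Fix a small $h_0$. The range $|h|\ge h_0$ contributes $O(1)$ to $Z$ and $\nabla_yZ$. For $4K\varepsilon\le|h|\le h_0$, the segment from $hT-y$ to $\Delta-y$ stays at distance at least $|h|/4$ from the origin. There the integrands differ by $O(|h|^{-1})$ and their $y$-gradients by $O(h^{-2})$. For $|h|\le4K\varepsilon$ the corresponding bounds are $C_K\varepsilon^{-1}$ and $C_K\varepsilon^{-2}$. Integration gives (c). ∎

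We also need that, for every kernel,
$$\oint T\times V^k_\delta\,ds=0,\qquad\oint\gamma\times(T\times V^k_\delta)\,ds=0.\tag{7}$$
To see this, mark the second integration point with a tilde and choose $\Phi$ with $\Phi'=k_\delta/2$. With that point held fixed,
$$k_\delta\,T\times(\Delta\times\tilde T)=k_\delta\,(T\cdot\tilde T)\Delta+\tilde T\,\partial_s\Phi(|\Delta|^2).$$
The first term contributes nothing to either integral, because $\Delta$ and $\gamma\times\Delta=\gamma\times\tilde\gamma$ are antisymmetric in the two points. The second contributes $0$ and $-\oint\!\oint\Phi\,T\times\tilde T=0$.

## 3. Proof of Theorem B

Without the term $wT$, equation (3) is a locally Lipschitz ODE on $C^1$ immersions. Its solution is transported by the smooth field
$$x\mapsto\oint k_\delta(|\gamma-x|^2)(\gamma-x)\times T\,ds.$$
For fixed $\varepsilon$, all derivatives of this field are bounded while $L\in[\frac12,2]$. So the solution is smooth and continues as long as this holds. Reparametrizing gives a solution of (3).

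In this section a prime on a function of $\sigma$ means $\partial=\partial_\sigma$. Write $f_a=f(\cdot+a)$ and $V=V^k_\delta[\gamma]$, and let $\Pi$ be the projection onto $T^\perp$. Differentiating (3) gives
$$L\,\partial_tT=\Pi V'+wT',\qquad\dot L=T\cdot V'+w'.\tag{8}$$

Fix $m\ge5$. Assume that $L\in[\frac12,2]$, that the chord-arc bound holds, and that $\|T\|_{H^{m-1}}$ is bounded. Implicit constants may depend on these bounds. Put $n^2=1+\|\partial^mT\|_{L^2}^2$. We shall prove
$$\frac{d}{dt}n^2\lesssim\ell\,n^2.\tag{9}$$

### Step 1. Reduction to a superposition of spin chains

For $|h|\le\frac12$ let $\bar T=\int_0^1T_{\theta h}\,d\theta$, so that $\gamma_h-\gamma=Lh\bar T$ and $c\le|\bar T|^2\le1$. Differentiating $V$ with the integration point fixed gives
$$V'=\int_{-1/2}^{1/2}\Big(\alpha(h,|\bar T|^2)\,T\times T_h+\beta(h,|\bar T|^2)(\bar T\cdot T)\,\bar T\times T_h\Big)\frac{dh}{(|h|+\varepsilon)^3},$$
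where
$$\alpha(h,q)=-L^2(|h|+\varepsilon)^3k_\delta(L^2h^2q),\qquad\beta(h,q)=-2L^4h^2(|h|+\varepsilon)^3k_\delta'(L^2h^2q).$$
Both functions are even in $h$. They and all their $q$-derivatives are bounded on $c\le q\le1$, uniformly in $h$ and $\varepsilon$.

Say that a function $f$ of $\sigma$ has *order* $j$ if
$$\|f\|_{L^\infty}\lesssim|h|^j,\qquad\|f\|_{H^{m-1}}\lesssim|h|^jn,\qquad\|f\|_{H^m}\lesssim|h|^{j-1}n.$$
By the tame product and composition estimates, orders add under multiplication. They are also preserved under multiplication by smooth functions of $T$ and $\bar T$.

Let $|a|,|b|\le|h|$. Then $T_a-T_b$ and $T_a\times T_b$ have order 1, and $1-T_a\cdot T_b=\frac12|T_a-T_b|^2$ has order 2. Thus $|\bar T|^2$ and $\bar T\cdot T$ can be replaced by $1$ in the integrand, with an error of order 3. Next,
$$T_a\times T_b=T\times T_b-T\times T_a+X,\qquad X=(T_a-T)\times(T_b-T).$$
The term $X$ has order 2. Its normal part $\Pi X=-T\times(T\times X)$ has order 3, because
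$$T\times X=(T\cdot T_b-1)(T_a-T)-(T\cdot T_a-1)(T_b-T).$$
Now use $\int h^2(|h|+\varepsilon)^{-3}dh\lesssim\ell$ and the evenness of $\alpha,\beta$. We obtain a finite signed measure $\mathfrak m$ with $\int a^2\,d|\mathfrak m|\lesssim\ell$ such that
$$\Pi V'=\int T\times(T_a+T_{-a})\,d\mathfrak m(a)+O_{H^m}(\ell n).\tag{10}$$
The integrand of $T\cdot V'$ has order 2. Hence (8) gives
$$\|w'\|_{L^\infty}\lesssim\ell,\qquad\|w\|_{H^m}\lesssim\ell n.\tag{11}$$

### Step 2. One spin chain

The expression $T\times(T_a+T_{-a})$ is the vector field of the Heisenberg chain, whose continuum limit was studied in [SSB]. We need the following uniform bound.

**Lemma 2.** $\ |\langle\partial^mT,\partial^m(T\times(T_a+T_{-a}))\rangle_{L^2}|\lesssim a^2n^2$.

*Proof.* Put $Y=\partial^mT$, $W=\partial^{m-1}T$, $D=T_a-T$ and $G=W_a-W$. Then $\|D\|_{H^{m-1}}\lesssim|a|n$ and $\|D\|_{W^{2,\infty}}\lesssim|a|$. Differentiating $|T|^2=1$ gives
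$$\|W\cdot T\|_{H^2}+\|Y\cdot T\|_{H^1}\lesssim n.$$
Since $T\times(T_a+T_{-a})=T\times D-(T\times D)_{-a}$, the pairing equals $-\sum_j\binom mjI_j$, where
$$I_j=\langle G',\partial^jT\times\partial^{m-j}D\rangle.$$
We have $I_0=0$. For $2\le j\le m-1$, one integration by parts gives
$$|I_j|\le\|G\|_{L^2}\|\partial^jT\times\partial^{m-j}D\|_{H^1}\lesssim a^2n^2.$$

For $I_1$, put $N=T\times T'$ and $e=G\cdot T$. The identity $e=(W\cdot T)_a-W\cdot T-W_a\cdot D$ shows that $\|e\|_{H^1}\lesssim|a|n$. Since $T'\perp T$,
$$I_1=\int(G'\cdot T)(N\cdot G)-e\,(N\cdot G')=\int(e'-G\cdot T')(N\cdot G)+(eN)'\cdot G=O(a^2n^2).$$

Finally, $I_m=\mathfrak b(Y,Y)$, where $\mathfrak b(f,g)=\langle f_a-f,g\times D\rangle$. Split $Y=Y^\perp+Y^\parallel$ with $Y^\parallel=(Y\cdot T)T$, so that $\|Y^\parallel\|_{H^1}\lesssim n$. Then $\mathfrak b(Y^\parallel,Y)=O(a^2n^2)$. The same holds for $\mathfrak b(Y^\perp,Y^\parallel)$, after moving the difference to the second factor. There remains
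$$\mathfrak b(Y^\perp,Y^\perp)=\int\det\big((Y^\perp)_a,Y^\perp,D\big).$$
The components of these three vectors along $T$ are $O(|a||Y_a|)$, $0$ and $O(a^2)$. Also $|D|\lesssim|a|$. So the determinant is $O(a^2|Y||Y_a|)$. ∎

By (11) and the usual commutator estimate, $|\langle\partial^mT,\partial^m(wT')\rangle|\lesssim\ell n^2$. Together with (8), (10) and Lemma 2, this proves (9).

### Step 3. Convergence

Choose $\eta_0>0$ so that curves within $H^5$-distance $\eta_0$ of any $\gamma^0(\tau)$ have $L\in(\frac12,2)$ and a uniform chord-arc bound. Work on the maximal initial subinterval of $I$ on which $\|\gamma^\varepsilon(t)-\gamma^0(\ell t)\|_{H^5}\le\eta_0$.

There $T$ is bounded in $H^4$. By (9) and induction on $m$, it is bounded in every $H^m$, so Lemma 1(a) applies. Since $T\cdot B'=0$, equation (8) gives $\dot L=O(1)$ and $w=O(1)$ in every $C^m$. Hence $L=1+O(1/\ell)$ and, in every $C^m$,
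$$\partial_\tau\gamma^\varepsilon=T\times T'+O(1/\ell),\qquad\partial_\tau T=T\times T''+O(1/\ell).$$
The difference $\Theta=T-T^0$ of the tangents satisfies
$$\partial_\tau\Theta=T\times\Theta''+\Theta\times(T^0)''+O(1/\ell).$$
Pairing with $\Theta-\Theta''$ gives $\partial_\tau\|\Theta\|_{H^1}^2\lesssim\|\Theta\|_{H^1}^2+\ell^{-2}$. Thus $\|\Theta\|_{H^1}\lesssim1/\ell$, and then $\|\gamma^\varepsilon-\gamma^0\|_{H^2}\lesssim1/\ell$.

Interpolation with the $H^8$ bound makes the $H^5$-distance $O(\ell^{-1/2})$, which is less than $\eta_0$. The subinterval is therefore all of $I$. ∎

## 4. An approximate solution with errors inside the core

In this section $k$ is matched, $\delta=\varepsilon L^{-1/2}$, $V=V^k_\delta[\gamma]$ and $U=U[\gamma]$. For a function $f(s,y)$ put
$$[f](x)=\oint f(s,x-\gamma(s))\,ds.$$
Then
$$\nabla[f]=[\nabla_yf],\qquad[T\cdot\nabla_yf]=[\partial_sf].\tag{12}$$
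If $f$ is supported in $|y|\le2\delta$, the chord-arc bound gives $|[f]|\lesssim\varepsilon\sup|f|$. Inside brackets, $U$ means $U(\gamma(s)+y)$.

### 4.1. Solving divergence equations in the tube

**Lemma 3.** *Let $f$ be smooth and supported in $|y|\le\delta$, with $|f|+\varepsilon|\nabla_yf|\lesssim\Theta\varepsilon^{-3}$ for some number $\Theta>0$.*

(a) *Suppose $f$ is scalar, $e=\int f\,dy=O(\Theta\varepsilon)$ and $\oint e\,ds=0$. Then $[f]=\operatorname{div}G$ with $|G|\lesssim\Theta/\varepsilon$.*

(b) *Suppose $f$ is vector-valued, and that $g=\int f\,dy$ and $m=\int y\times f\,dy$ are $O(\Theta\varepsilon^2)$. Suppose also that $\oint g\,ds=\oint(\gamma\times g+m)\,ds=0$. Then $[f]=\operatorname{div}S$ with $S$ symmetric and $|S|\lesssim\Theta/\varepsilon$.*

*The fields $G$ and $S$ are smooth, are supported within $2\delta$ of $\gamma$, and depend smoothly on time if the data do.*

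*Proof.* A smooth mean-zero function supported in a cube is the divergence of a smooth field supported in that cube. Successive one-variable integration gives a linear operator doing this, bounded on $C^0$ and on $C^1$. We use it on $[-\delta,\delta]^3$, where it gains a factor $\delta$.

For (a), choose a periodic $\tilde e$ with $\tilde e_s=e$ and $\tilde e(0)=0$. Put
$$\tilde f=f-e\rho_\delta+\tilde e\,T\cdot\nabla\rho_\delta.$$
By (12), $[\tilde f]=[f]$. The function $\tilde f$ obeys the same bounds as $f$ and has zero mean for each $s$. Solve on the cube and take the bracket.

For (b), choose $n$ and $q$, vanishing at $s=0$, with $n_s=g$ and $q_s=m-T\times n$. They are periodic by hypothesis, since $\oint T\times n=-\oint\gamma\times g$. Put
$$\tilde f=f-g\rho_\delta+n\,T\cdot\nabla\rho_\delta-\tfrac12\nabla\rho_\delta\times q_s+\tfrac12T\cdot\nabla(\nabla\rho_\delta\times q).$$
Again $[\tilde f]=[f]$, and $\tilde f$ obeys the same bounds as $f$. Since $\int y\times(\nabla\rho_\delta\times q_s)\,dy=2q_s$, both $\int\tilde f\,dy$ and $\int y\times\tilde f\,dy$ vanish.

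Write $\tilde f_i=\partial_jA_{ij}$ on the cube. The antisymmetric part of $A$ has zero mean, so it equals $\partial_lb_{ijl}$ with $b_{ijl}=-b_{jil}$. The symmetric tensor
$$\tfrac12(A_{ij}+A_{ji})+\partial_l(b_{ilj}+b_{jli})$$
has divergence $\tilde f$ and size $O(\Theta\varepsilon^{-2})$. Its bracket is $S$. ∎

### 4.2. Momentum

**Lemma 4.** *Let $\gamma(t)$ be a smooth bounded family with $|\partial_t\gamma|+|\dot L|\lesssim\ell$. There are a smooth $p_0$ and a smooth symmetric $R_0$, with $R_0$ supported within $2\delta$ of $\gamma$, such that*
$$\partial_tU+\operatorname{div}(U\otimes U+R_0)+\nabla p_0=4\pi[\rho_\delta\,T\times(V-\partial_t\gamma)],\qquad|R_0|\lesssim\ell/\varepsilon.\tag{13}$$

*Proof.* Put $\nu=\dot\delta/\delta=-\dot L/(2L)$, so that $\partial_t\rho_\delta=-\nu\operatorname{div}(y\rho_\delta)$. Differentiating $\omega=4\pi[\rho_\delta T]$ and using (12) gives $\partial_t\omega=4\pi\operatorname{curl}[\rho_\delta(\partial_t\gamma+\nu y)\times T]$. Hence
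$$\partial_tU+\omega\times U+\nabla\mathcal B=4\pi[\rho_\delta\,T\times(U-\partial_t\gamma-\nu y)]\tag{14}$$
for a smooth $\mathcal B=O(|x|^{-2})$.

The leading part of the right side is balanced by the core pressure. Viewing $\rho_\delta$ as a function of the radius, define
$$P(s,y)=4\pi\int_{|y^\perp|}^\infty\rho_\delta\Big(\sqrt{r^2+(y\cdot T)^2}\Big)\,\Omega(r)\,r\,dr.$$
This is $\delta^{-3}$ times a smooth function of $(T,y/\delta)$. It is even in $y$, is supported in $|y|\le\delta$, and satisfies
$$\nabla P-T\,(T\cdot\nabla P)=-4\pi\rho_\delta\Omega\,y^\perp=4\pi\rho_\delta\,T\times U_0.$$
By (6), $\int P\,dy=-\frac12\int y^\perp\cdot\nabla P\,dy=2\pi$.

Put $p_0=\mathcal B-\frac12|U|^2-[P]$. By (12), equation (14) becomes (13) provided that $-\operatorname{div}R_0=[f]$, where
$$f=4\pi\rho_\delta\,T\times(Z-V-\nu y)-\partial_s(PT).$$
We apply Lemma 3(b) with $\Theta=\ell$. The pointwise bounds follow from Lemma 1.

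*The force.* Since $U_0$ is odd, $\int\rho_\delta Z\,dy=(\rho_\delta*U)(\gamma)=V^{k^{\rho\rho}}_\delta$. Call this field $\tilde V$. Since $T\times B=-T_s$,
$$g=4\pi T\times(\tilde V-V)-2\pi T_s=4\pi\,T\times(\tilde V+\tfrac12B-V).$$
By (4) and Lemma 1(b), $g=O(\varepsilon^2\ell)$. By (7) and $\oint T_s=\oint\gamma\times T_s=0$, we have $\oint g=\oint\gamma\times g=0$.

*The torque.* The terms with $V$ and $P$ are even in $y$ and contribute nothing. The term with $\nu$ contributes a constant multiple of $\nu\delta^2T$.

For the remaining term write $y\rho_\delta=-\delta^2\nabla\phi_\delta$, where $\phi(y)=\int_{|y|}^\infty\rho(r)r\,dr$ and $\phi_\delta=\delta^{-3}\phi(\cdot/\delta)$. As $\operatorname{div}U=0$,
$$\int\rho_\delta\,y\times(T\times U)\,dy=-\delta^2\int\phi_\delta\,T\cdot\nabla U\,dy=-\delta^2\,\partial_s\big((\phi_\delta*U)(\gamma)\big).$$
The same integral with $U_0$ vanishes, because $T\cdot\nabla U_0=0$. Moreover, $(\phi_\delta*U)(\gamma)$ is a constant multiple of $V^{\hat k}_\delta$, where $\hat k$ is the kernel of $\phi*\rho*|x|^{-1}/\int\phi$. Lemma 1(a) now gives $m=O(\varepsilon^2\ell)$. Both contributions are $s$-derivatives of periodic functions, so $\oint m\,ds=0$. ∎

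For the rest of this section, $\gamma=\gamma^\varepsilon$ is the solution from Theorem B with $\vartheta=\frac12$. The right side of (13) then vanishes, and $\nu=O(1)$.

### 4.3. Energy

**Lemma 5.** *There are smooth $E_0$ and $F_0$, supported within $2\delta$ of $\gamma$, with $|E_0|\lesssim1/\varepsilon$ and $|F_0|\lesssim\ell/\varepsilon^2$, such that*
$$\partial_t\big(\tfrac12|U|^2+E_0\big)+\operatorname{div}\big((\tfrac12|U|^2+p_0)U+F_0\big)=0.$$

*Proof.* Multiplying (14) by $U$ gives
$$\partial_t\tfrac12|U|^2+\operatorname{div}(\mathcal BU)=[f],\qquad f=-4\pi\rho_\delta\,U\cdot\big(T\times(V+\nu y)\big).$$
Use $\tilde V=V-\frac12B+O(\varepsilon^2\ell)$, identity (6) and Lemma 1(c). They give
$$e:=\int f\,dy=2\pi\,V\cdot T_s-4\pi\nu+O(\varepsilon\ell).$$
In particular $e=O(\ell)$. Since $\oint V\cdot T_s\,ds=-\dot L=2\nu L$, the two main terms cancel on integration:
$$\bar e:=\oint e\,ds=O(\varepsilon\ell).$$
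This is where conservation of the core volume is used.

Let $\varrho=[\rho_\delta]/L$. It satisfies $\partial_t\varrho+\operatorname{div}j=0$ with $j=[\rho_\delta(\partial_t\gamma+\nu y)]/L$, and $\varrho=O(\varepsilon^{-2})$, $j=O(\ell\varepsilon^{-2})$. Apply Lemma 3(a) to $f-\bar e\rho_\delta/L$ with $\Theta=\ell/\varepsilon$. We get $[f]=\bar e\varrho+\operatorname{div}G$ with $|G|\lesssim\ell/\varepsilon^2$.

Put $\mathcal E(t)=\int_0^t\bar e$, which is $O(\varepsilon)$ on $I$, and set
$$E_0=-\mathcal E\varrho,\qquad F_0=[PZ]-G-\mathcal Ej.$$
The bounds are immediate. The identity follows from
$$\mathcal BU=(\tfrac12|U|^2+p_0)U+[PU_0]+[PZ]$$
and from $\operatorname{div}_y(PU_0)=0$, which holds because $P$ is axisymmetric. ∎

### 4.4. Particles stay near the filament

**Lemma 6.** *There is $K$, independent of $\varepsilon$, with the following property. A trajectory of $U$ that comes within $2\delta$ of $\gamma(t)$ at some time in $I$ is within $K\varepsilon$ of $\gamma(t)$ at all times in $I$.*

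*Proof.* Consider a time interval on which the distance $r$ satisfies $2\delta\le r\le K\varepsilon$, with $r=2\delta$ at one endpoint. The constants in $O(\cdot)$ below are independent of $K$, once $\varepsilon\le\varepsilon_0(K)$.

Write the trajectory as $\gamma(t,\sigma(t))+y$ with $y\perp T$ and $|y|=r$. Differentiating $y\cdot T=0$ and using Lemma 1(c) gives $\dot\sigma=O(\ell)$. Hence $\dot y=2r^{-2}T\times y+O(\ell)$, and
$$\frac d{dt}(T_s\cdot y)=-2r^{-2}B\cdot y+O(\ell).\tag{15}$$

We also have exactly $r\dot r=y\cdot(U-V)$. Since $r\ge\delta$,
$$y\cdot U=\int|\Delta-y|^{-3}\,y\cdot(\Delta\times T(s+h))\,dh.$$
Here $|\Delta-y|^2=|\Delta|^2+r^2+O(rh^2)$. Dropping the last term changes the integrand by $O(r^2h^4(|h|+r)^{-5})$. Therefore
$$y\cdot U=y\cdot V^{k^R}_r+O(r^2\ell).$$
Put $X=\log(r/\delta)\ge\log2$ and $c_1=c(k^R)-c(k)$. Lemma 1(b), applied to $k^R_{r/\delta}$ and $k$, gives
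$$|V^{k^R}_r-V-(c_1-X)B|\le C_K\varepsilon^2\ell.$$
Thus
$$\dot X=(c_1-X)\,r^{-2}B\cdot y+O(\ell).$$

By (15), the large term cancels in the derivative of
$$\tilde X=X+\tfrac12(c_1-X)\,T_s\cdot y.$$
We obtain $|d\tilde X/dt|\le C\ell X$, and $|\tilde X-X|\le X/2$. Gronwall's inequality bounds $X$ by $3e^{C\tau_*}$ in either time direction. This bound does not depend on $K$, so for large $K$ the distance never reaches $K\varepsilon$. ∎

## 5. Convex integration in a material region

We remove the errors by the method of De Lellis and Székelyhidi [DS], using Mikado flows [DaS]. The use of cubic moments to correct the energy flux is due to Isett [I], and the use of disjoint shifted pipes to De Lellis and Kwon [DK]. Compactly supported corrections appear in [IO]. We need compact support and the local energy equality together, so we give a full proof.

A **state** is a smooth quadruple $z=(v,M,E,F)$ on $I\times\mathbb R^3$, with $M$ symmetric, such that
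$$\operatorname{div}v=0,\qquad\partial_tv+\operatorname{div}M=0,\qquad\partial_tE+\operatorname{div}F=0.\tag{16}$$
Its pressure and its defects are
$$p=\tfrac13(\operatorname{tr}M-2E),\qquad R=M-v\otimes v-p\,\mathrm{Id},\qquad J=F-(E+p)v-Rv.$$
Thus $E=\frac12|v|^2+\frac12\operatorname{tr}R$. When $R=J=0$, system (16) is (1) together with the local energy equality.

**Proposition 7.** *There are absolute constants $c_0,C>0$ with the following property. Let $z_0$ be a state with velocity $U$. Let $d$ be smooth, with $\partial_td+U\cdot\nabla d=0$ and $\mathcal D=\{d\le1\}$ compact. Suppose that the defects vanish on $\{d>0\}$, and that $|R|\le c_0A^2$ and $|J|\le c_0A^3$ for some $A>0$.*

*Then (16) has a locally $C^{1/100}$ weak solution with zero defects that equals $z_0$ outside $\mathcal D$. Its velocity $u$ satisfies $|u-U|\le CA$.*

*Proof.* Let $N_0$ be large, and put $N_{q+1}=N_q^7$, $A_0=A$ and $A_{q+1}=N_q^{-1/2}$. Fix a box in $I\times\mathbb R^3$ containing a relative neighbourhood of $\mathcal D$. We construct states $z_q$, uniformly bounded on this box, such that:

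- $z_q=z_0$ on $\{d>1-2^{-q}\}$;
- $|R_q|\le c_0A_q^2$ and $|J_q|\le c_0A_q^3$;
- $|\nabla_{t,x}z_q|\le N_q$ on the box.

We describe one step and drop the index $q$. Put $\mu=N^4$ and $\lambda=N^6$. The sign $\approx$ means equality up to $O(N/\mu+\mu/\lambda)=O(N^{-2})$. Implicit constants may depend on $z_0,d,A_0$, but not on $q$ or $N_0$.

**Step 1. Adding energy.** Let $\zeta\in[0,1]$ be a smooth function of $d$ that equals $1$ for $d\le1-2^{-q}$ and $0$ for $d\ge1-2^{-q-1}$, with $|\partial^n\zeta|\lesssim2^{qn}$. It is transported by $v$, because $v=U$ wherever its derivative is nonzero. So
$$\tilde E=E+\tfrac32A^2\zeta^2,\qquad\tilde F=F+\tfrac32A^2\zeta^2v$$
define a new state. It has pressure $\tilde p=p-A^2\zeta^2$, stress defect $\tilde R=R+A^2\zeta^2\mathrm{Id}$, and the same $J$.

**Step 2. Pipes and amplitudes.** Let $\xi_1,\dots,\xi_6$ be the vectors $(e_i\pm e_j)/\sqrt2$ with $i<j$. Let $\xi_7,\xi_8,\xi_9$ be $e_1,e_2,e_3$. Every symmetric matrix $S$ equals $\sum_{k\le6}\Gamma_k(S)\,\xi_k\otimes\xi_k$, where $\Gamma_k$ is linear and $\Gamma_k(\mathrm{Id})=\frac12$.

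Fix a small absolute constant $r_0$. Choose $h_k\in C^\infty(\mathbb T^3)$, supported within $r_0$ of the circle $\mathbb R\xi_k$, such that
$$\xi_k\cdot\nabla h_k=0,\qquad\langle h_k\rangle=0,\qquad\langle h_k^2\rangle=1.$$
Here $\langle\cdot\rangle$ is the mean. Require also that $\langle h_k^3\rangle=0$ for $k\le6$ and $\langle h_k^3\rangle\ne0$ for $k\ge7$.

Take $\chi_j=\chi(\mu(t,x)-j)$ for $j\in\mathbb Z^4$, with $0\le\chi\in C_c^\infty((-1,1)^4)$ and $\sum\chi_j^2=1$. Put $\theta=\sum\chi_j^3$, which is bounded below. Keep only those $j$ for which $\operatorname{supp}\chi_j$ meets $\mathcal D$. Let $v_j,R_j,J_j,\tilde p_j$ be the values at one point of that intersection. On $\operatorname{supp}\chi_j$ they differ from $v,R,J,\tilde p$ by $O(N/\mu)$.

For $\alpha=(j,k)$ with $k\ge7$, set
$$b_\alpha=\chi_j\Big(\frac{2J_j\cdot\xi_k}{\theta\langle h_k^3\rangle}\Big)^{1/3},\qquad a_\alpha=\zeta b_\alpha,\qquad Q=\sum_{j,\;k\ge7}b_\alpha^2\,\xi_k\otimes\xi_k.$$
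For $k\le6$, set
$$a_\alpha=\zeta\chi_j\,\Gamma_k(A^2\mathrm{Id}+R_j-Q)^{1/2}.$$
We have $|Q|\le Cc_0^{2/3}A^2$. So for small $c_0$ the quantity under the square root is at least $A^2/4$. Consequently $|a_\alpha|\le CA$ with $C$ absolute, and $|\partial^na_\alpha|\lesssim A\mu^n$. Since $\zeta=1$ on the supports of $R$ and $J$,
$$\sum_\alpha a_\alpha^2\,\xi_k\otimes\xi_k\approx\tilde R,\qquad\tfrac12\sum_\alpha a_\alpha^3\langle h_k^3\rangle\,\xi_k\approx J.\tag{17}$$

**Step 3. Disjointness.** Let $y_\alpha=\lambda(x-v_jt)+\eta_\alpha\in\mathbb T^3$, and put
$$W=\sum_\alpha a_\alpha\,h_k(y_\alpha)\,\xi_k.$$
We choose the shifts $\eta_\alpha$ so that at most one term is nonzero at each point.

Suppose the cells of $\alpha=(j,k)$ and $\alpha'=(j',k')$ overlap. Then $y_\alpha-y_{\alpha'}$ depends only on $t$, and it varies by $O(\lambda N/\mu^2)=O(1/N)$ on the overlap. So the two pipes are disjoint if, at one time in the overlap, $y_\alpha-y_{\alpha'}$ is at distance at least $3r_0$ from the subtorus $\mathbb R\xi_k+\mathbb R\xi_{k'}$.

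This subtorus has dimension at most two, so the excluded set of shifts has measure $O(r_0)$. Each index has fewer than $9\cdot3^4$ neighbours. For small $r_0$ the shifts can therefore be chosen one after another.

**Step 4. Exact increments.** Fix $\alpha$, and write $\xi=\xi_k$, $\partial_\xi=\xi\cdot\nabla$ and $D=\partial_t+v_j\cdot\nabla$. Let $b$ be supported in $\operatorname{supp}(\zeta\chi_j)$ with $|\partial^nb|\lesssim\mu^n$. Let $H\in C^\infty(\mathbb T^3)$ have zero mean and satisfy $\partial_\xi H=0$. Put
$$\psi=\lambda^{-2}\,b\;(\Delta^{-1}H)(y_\alpha),$$
where $\Delta$ now denotes the Laplacian. Then $\Delta\psi\approx bH(y_\alpha)$. Every second derivative of $\psi$ that contains $\partial_\xi$ or $D$ is $\approx0$, because these two operators act only on $b$.

Define
$$S=\xi\otimes\nabla\psi+\nabla\psi\otimes\xi-2\partial_\xi\psi\,\mathrm{Id},\qquad w=\operatorname{div}S=\xi\Delta\psi-\nabla\partial_\xi\psi.$$
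Then $\operatorname{div}w=0$. Direct differentiation shows that each of the following increments solves (16) exactly. Components not listed are zero.

- **(I)** $\delta v=w\approx bH\xi$, and $\delta M=v_j\otimes w+w\otimes v_j-DS\approx bH(v\otimes\xi+\xi\otimes v)$.
- **(II)** $\delta M=\xi\otimes\xi\,\Delta\psi-\xi\otimes\nabla\partial_\xi\psi-\nabla\partial_\xi\psi\otimes\xi+\partial_\xi^2\psi\,\mathrm{Id}\approx bH\,\xi\otimes\xi$.
- **(III)** $\delta E=\Delta\psi\approx bH$, and $\delta F=v_j\Delta\psi-D\nabla\psi\approx bHv$.
- **(IV)** $\delta F=w\approx bH\xi$.

For each $\alpha$, with $a=a_\alpha$ and $h=h_k$, add to $(v,M,\tilde E,\tilde F)$ the increments with the following products $bH$:

| Type | Products $bH$ |
|---|---|
| (I) | $ah$ |
| (II) | $a^2(h^2-1)$ |
| (III) | $(v_j\cdot\xi)ah$ and $\frac12a^2(h^2-1)$ |
| (IV) | $(\frac12\lvert v_j\rvert^2+\tilde p_j)ah$, $\ (v_j\cdot\xi)a^2(h^2-1)$ and $\frac12a^3(h^3-\langle h^3\rangle)$ |

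Call the resulting state $z_{q+1}=(v^+,M^+,E^+,F^+)$. Only boundedly many increments are nonzero at each point. By disjointness and (17),
$$\begin{aligned}
v^+&\approx v+W,\\
M^+&\approx M+v\otimes W+W\otimes v+W\otimes W-\tilde R=(v+W)\otimes(v+W)+\tilde p\,\mathrm{Id},\\
E^+&\approx\tilde E+v\cdot W+\tfrac12|W|^2-\tfrac12\operatorname{tr}\tilde R=\tfrac12|v+W|^2,\\
F^+&\approx\tilde F+(E^+-\tilde E)v+\big(\tfrac12|v+W|^2+\tilde p\big)W-\tilde Rv-J\approx(E^++\tilde p)(v+W).
\end{aligned}$$
The new defects are therefore $O(N_q^{-2})$. For large $N_0$ this is at most $c_0A_{q+1}^3\le c_0A_{q+1}^2$. The first derivatives of $z_{q+1}$ are $O(\lambda)$, hence at most $N_{q+1}$. All changes are supported in $\operatorname{supp}\zeta$.

**Step 5. Convergence.** The first step bounds $z_1$ independently of $N_0$, and gives $|v_1-U|\le CA_0+O(N_0^{-2})$. For $q\ge1$,
$$\|z_{q+1}-z_q\|_{C^0}\lesssim A_q=N_{q+1}^{-1/98},\qquad\|z_{q+1}-z_q\|_{C^1}\lesssim N_{q+1}.$$
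The sum $\sum_{q\ge1}A_q$ tends to zero as $N_0\to\infty$. This preserves the uniform bound and closes the induction. By interpolation, $z_q-z_0$ converges in $C^{1/100}$. The limit state has all the stated properties. ∎

## 6. Proofs of Theorems A and C

**Proof of Theorem A.** Take a matched kernel and $\vartheta=\frac12$. Theorem B gives $\gamma^\varepsilon$ and assertion 2. By Lemmas 4 and 5,
$$z_0=\Big(U,\ \ U\otimes U+p_0\mathrm{Id}+R_0,\ \ \tfrac12|U|^2+E_0,\ \ (\tfrac12|U|^2+p_0)U+F_0\Big)$$
is a state. Its pressure differs from $p_0$ by $O(\ell/\varepsilon)$. Its defects are supported within $2\delta$ of $\gamma^\varepsilon$. Since $|U|\lesssim1/\varepsilon$ there, they satisfy
$$|R|\lesssim\ell/\varepsilon,\qquad|J|\lesssim\ell/\varepsilon^2.$$

Let $\mathcal S\subset I\times\mathbb R^3$ be the union of the trajectories of $U$ that meet the closed $2\delta$-tube. It is compact, and by Lemma 6 it lies in the $K\varepsilon$-tube. Choose a smooth $d(0,\cdot)$ that equals $0$ on the initial slice of $\mathcal S$ and $2$ outside a small neighbourhood of that slice. Transport it by $U$. If the neighbourhood is small enough, $\{d\le1\}$ lies in the $2K\varepsilon$-tube.

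Apply Proposition 7 with $A=C(\ell/\varepsilon^2)^{1/3}$, and let $D_t=\{d(t,\cdot)\le1\}$. We obtain a Hölder continuous solution satisfying the local energy equality and assertion 4. Outside $D_t$ we have $u=U$. By Newton's theorem, $U$ agrees there with the field $u_{\rm line}$ of the line vortex. Since $d$ is transported by $U$, assertion 3 follows.

The energy flux is $O(|x|^{-5})$ at infinity, so the total energy is constant. Moreover,
$$\tfrac12\|U\|_{L^2}^2=2\pi\oint\!\!\oint(\rho_\delta*\rho_\delta*|x|^{-1})(\gamma-\tilde\gamma)\,T\cdot\tilde T\,ds\,d\tilde s=4\pi L\ell+O(1).\tag{18}$$
Since $L=1+O(1/\ell)$ and $\|u-U\|_{L^2}\lesssim(\varepsilon\ell)^{1/3}$, assertion 1 follows.

Finally, $\|u-U\|_{L^1}+\|U-u_{\rm line}\|_{L^1}\lesssim\varepsilon$. This gives (5) with $\gamma^\varepsilon$ in place of $\gamma^0$ and $\varepsilon$ in place of $1/\ell$. The ruled surface between $\gamma^\varepsilon(\tau/\ell)$ and $\gamma^0(\tau)$ has area $O(1/\ell)$, so Stokes' theorem gives (5). ∎

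**Proof of Theorem C.** Put $e=\ell^{-1}T\times(V-\partial_t\Lambda^\varepsilon)$. This field is normal to the curve. It is bounded in every $C^m_{\tau,\sigma}$, because each such derivative of the integrand defining $V$, written in the parameter $\sigma$, is $O(h^2(|h|+\varepsilon)^{-3})$.

Use tubular coordinates $x=\Lambda^\varepsilon(\sigma)+y$ with $y\perp T$. Let $\zeta$ be a cutoff of fixed small width that equals $1$ near the curve, and set
$$\psi=\chi(\tau)\operatorname{curl}\big(\zeta\,((T\times e)\cdot y)\,T\big).$$
This field is divergence-free, compactly supported and bounded in $C^2_{\tau,x}$. On the curve it equals $\chi\,(T\times e)\times T=\chi e$.

Test both (1) and (13), with $\gamma=\Lambda^\varepsilon$, against $\psi$ with respect to $dx\,d\tau$, and subtract. The terms on the left are bounded as follows:

- The time derivative contributes $O(\ell\eta)$.
- The quadratic term contributes $O(\ell^{1/2}\eta)$, by (18).
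- The stress $R_0$ contributes $O(\ell\varepsilon)$, since its support has volume $O(\varepsilon^2)$.

The right side equals $4\pi\ell\int\chi\oint|e|^2\,ds\,d\tau+O(\ell\varepsilon)$. Hence $\int\chi\oint|e|^2\,ds\,d\tau\lesssim\eta+\varepsilon$, which is the claim. ∎
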